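\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm, times}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Interacting dynamical systems on self-similar networks: synchronization,
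symmetry breaking, and spectral dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that identical Kuramoto oscillators driven by weak noise synchronize on every network of
spectral dimension greater than two, uniformly in the size of the network. The network needs no
symmetry. We assume only a Sobolev inequality and a summability condition on the weights, which
holds for graphs of bounded degree and for summable power-law kernels. The result covers oscillators
on the circle and on the two-sphere. Equivalently, the classical XY and Heisenberg models have
long-range order at low temperature on all such networks.

For self-similar networks this gives a dichotomy in terms of the spectral gap: synchronization
survives the thermodynamic limit if the spectral dimension exceeds two, and it is destroyed by
arbitrarily weak noise if the dimension is less than two. For example, the Menger sponge synchronizes
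and the Sierpinski gasket does not.

The proof uses neither reflection positivity nor an expansion. We pin the oscillators and release them
gradually. The Lee--Yang property shows that the pins interact as the nodes of an electrical
network, and that little conductance is lost when well-aligned oscillators are released.
\end{abstract}

\noindent{\small 2020 {\it Mathematics Subject Classification.} 34C15, 82B26, 28A80, 60K35.}

\noindent{\small{\it Keywords and phrases.} Interacting particle system, Kuramoto model,
self-similar network, spectral dimension, long-range order, Heisenberg model, Lee--Yang theorem.}

\section{Introduction}

A network of coupled oscillators is an interacting particle system (IPS) in which attraction between
neighbors competes with disorder or noise. The basic question about such a system is whether the
attraction can keep an arbitrarily large population coherent, and how the answer depends on the
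network. When every oscillator feels the average of many others, the question is decided by a
mean-field equation. This regime is well understood for the Kuramoto model on complete graphs
\cite{BGP10, Ban26} and on convergent graph sequences \cite{ChiMed19, Cop22}.

Medvedev \cite{Med26} extended the mean-field theory to networks that approximate self-similar sets,
with the aim of understanding how organization across scales affects collective dynamics. He showed
that a self-similar IPS with an integrable kernel is isomorphic to a graphon IPS (see also
\cite{MedTre26}), and he proposed stochastic forcing and the transition to synchronization on
self-similar networks as problems for further study. The isomorphism has a notable consequence.
In the mean-field regime the fractal enters only as a measure space, and its geometry can be
transferred to the kernel. Geometry becomes decisive when the interactions are local, or when the
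kernel is not integrable at the diagonal. Then each oscillator is dominated by a few neighbors, and no
mean-field reduction is available. This is the regime of the present paper.

For identical oscillators with noise, the stationary state is the Gibbs measure of the XY model, or of
the classical Heisenberg model if the oscillators move on the two-sphere. Synchronization thus means
the breaking of a continuous symmetry. It has long been expected that this phenomenon is governed
by the \emph{spectral dimension} $d_s$ of the network, with critical value $2$
\cite{Cas92, BCV99}; see \cite{MTB19} for related predictions for the Kuramoto model. One half of this
picture is classical: there is no order on recurrent graphs \cite{Mer67, Cas92, MerWag94}. Physical
arguments for a converse were given in \cite{BCV99}, but we are not aware of a mathematical proof.

The known methods for proving order require additional structure. Infrared bounds \cite{FSS76} rely
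on reflection positivity, which is lost even on $\Z^3$ once the couplings are inhomogeneous.
Balaban's renormalization group (\cite{Bal95} and its sequels) and the duality methods for the XY model
\cite{FroSpe82, KenKin86} were developed for Euclidean lattices. For the XY model, correlation
inequalities extend the reach of such results, for instance to long-range chains \cite{KunPfi76} and
to percolation clusters \cite{DarGar23}. The work closest to ours in its aim is that of Garban and
Spencer \cite{GarSpe22}. Their method gives order for the XY model on graphs that carry a random path
with exponential intersection tails. For Heisenberg spins it requires a special quenched disorder. By
contrast, for percolation and the Ising model, a phase transition is known to exist under assumptions
on the random walk alone \cite{DGRSY20, EST24}.

We prove a result of this generality for continuous symmetry. Suppose that the network satisfies a
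Sobolev inequality with constant $A$ in some dimension $d>2$, and that its weights obey a mild
summability condition. Then, for all sufficiently large ratios $\beta$ of coupling to noise,
\[
 \la \cos(\theta_x-\theta_y)\ra \ge 1-\frac{C_0A}{\beta}\qquad\mbox{for all nodes } x,y,
\]
where $C_0$ is an absolute constant. The same holds on the two-sphere (Theorem~\ref{thm.main}). The
condition $d>2$ and the order $\beta^{-1}$ are both optimal. As consequences, we determine which
self-similar networks with $d_s\neq 2$ synchronize (Theorem~\ref{thm.ss}), and we show that the XY and
Heisenberg models order on a vertex-transitive graph if and only if it is transient. To our knowledge,
the Heisenberg case is new even for $\Z^3$ with arbitrary nearest-neighbor couplings between $1$
and $2$.

The idea of the proof is as follows. Pin some of the oscillators and measure the free energy cost of
twisting the pins. To second order, this cost is the Dirichlet form of an electrical network on the
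pins. If all oscillators are pinned, it is the Dirichlet form of the original network. In a linear
model, releasing pins would leave the effective conductances between the remaining pins unchanged.
We show that in the nonlinear model the release of $m$ well-aligned oscillators loses at most a factor
$Cm^{\epsilon}$, with $\epsilon$ small. A dimension greater than two provides a gain by a fixed
power, which absorbs this loss. Large conductances force alignment in turn, and the argument closes by
induction.

The estimate of the loss comes from the Lee--Yang property. For rotators this property goes back to
Asano, Dunlop, and Newman \cite{Asa70, DunNew75, Dun79}. We derive the form that we need from the
calculus of stable polynomials of Lieb and Sokal \cite{LieSok81}; one step is the partial symmetrization
of \cite{BBL09}. Passing gradually from a Gaussian model to a nonlinear one is also the strategy of
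\cite{DGRSY20}. We recall, although we cannot supply a reference, that pinning has been combined with
stable polynomials in recent work on the quantum Heisenberg ferromagnet, and we claim no priority for
this combination as such. The estimates on which our proof rests are Lemmas~\ref{lem.rigid} and
\ref{lem.release}.

In the next section, we formulate the model and the main results. Section~\ref{sec.stable} contains
the necessary background from complex analysis. In Section~\ref{sec.pinned}, we study pinned networks
and estimate the effect of releasing pins. The main theorems are proved in Section~\ref{sec.proofs} and
applied to specific fractals in Section~\ref{sec.examples}. Section~\ref{sec.discuss} lists open problems.
A lemma on holomorphic functions is proved in the Appendix.

\section{Stochastic IPS on networks}\label{sec.model}

\subsection{The model}

A \emph{network} is a finite set $V$ with weights $J_{uv}=J_{vu}\ge 0$, $J_{uu}=0$. Consider the Kuramoto
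model of identical oscillators forced by independent Brownian motions:
\begin{equation}\label{KM}
 d\theta_u=\Big(\Omega+\sum_{v\in V}J_{uv}\sin(\theta_v-\theta_u)\Big)dt+\sqrt{2/\beta}\,d\mathsf{B}_u,
 \qquad u\in V.
\end{equation}
After passing to a rotating frame and setting $S_u=(\cos\theta_u,\sin\theta_u)$, this is the case $n=2$ of
the following IPS on the unit sphere $\Sph^{n-1}\subset\R^n$:
\begin{equation}\label{sphere}
 dS_u=(I-S_uS_u^{\mathsf T})\circ\Big(\sum_{v\in V}J_{uv}S_v\,dt+\sqrt{2/\beta}\,d\mathsf{B}_u\Big).
\end{equation}
Throughout the paper, $n\in\{2,3\}$. The invariant measure of \eqref{sphere} is proportional to
\begin{equation}\label{Gibbs}
 e^{\cH(S)}\prod_{u\in V} dS_u,\qquad \cH(S)=\beta\sum_{\{u,v\}}J_{uv}\,S_u\cdot S_v ,
\end{equation}
where $dS$ is the uniform probability measure on the sphere. We write $\la\cdot\ra$ for the
corresponding expectation. The diffusion \eqref{sphere} is nondegenerate on a compact connected manifold.
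Hence, for every initial condition, the order parameter $r(t)=|V|^{-1}\sum_u S_u(t)$ satisfies
\begin{equation}\label{order}
 \lim_{t\to\infty}\frac1t\int_0^t|r(t')|^2dt'=|V|^{-2}\sum_{x,y\in V}\la S_x\cdot S_y\ra
 \qquad\mbox{almost surely.}
\end{equation}

The Laplacian, the Dirichlet form, and the effective resistance of the network are
\[
 (L\psi)_u=\sum_vJ_{uv}(\psi_u-\psi_v),\quad
 \cE(\psi)=\sum_{\{u,v\}}J_{uv}(\psi_u-\psi_v)^2,\quad
 R(x,y)=\sup_\psi\frac{(\psi_x-\psi_y)^2}{\cE(\psi)}.
\]
For $X\subset V$, the form $\cE^X$ is obtained by keeping only the pairs $\{u,v\}\subset X$. The norms
$\|\cdot\|_q$ and the inner product $(\cdot,\cdot)$ refer to the counting measure.

Large resistance prevents synchronization. We record this classical fact \cite{Mer67} in a form suited
to our setting.

\begin{lemma}\label{lem.MW}
On every connected network, $\la S_x\cdot S_y\ra^2\le \beta/(\beta+R(x,y))$.
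\end{lemma}
\begin{proof}
Let $x\ne y$ and condition on $S_y=e_1$, so that $m:=\la S_x\cdot S_y\ra$ is the mean of the first
component $S_x^{(1)}$. Choose $\phi$ with $\phi_x=1$, $\phi_y=0$, and $\cE(\phi)=1/R(x,y)$. Let
$\partial$ generate the rotation of each $S_u$ in the first coordinate plane with angular speed $\phi_u$.
Integration by parts gives $m=-\la S_x^{(2)}\partial\cH\ra$ and
$\la(\partial\cH)^2\ra=-\la\partial^2\cH\ra\le\beta\cE(\phi)$. Since $\la (S_x^{(2)})^2\ra\le 1-m^2$,
the Cauchy--Schwarz inequality yields $m^2\le(1-m^2)\beta/R(x,y)$.
\end{proof}

\subsection{Synchronization on general networks}

We make two assumptions. The first one says that very weak links carry little total weight: for some
$\sigma\in(0,1)$ and $B\ge 1$,
\begin{equation}\label{local}
 \sum_{v}\big(J_{uv}+J_{uv}^{1-\sigma}\big)\le B\qquad\mbox{for all } u\in V.
\end{equation}
The second one is a Sobolev inequality: for some $q\in(2,\infty)$ and $A>0$,
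\begin{equation}\label{Sobolev}
 \min_{c\in\R}\|\psi-c\|_q^2\le A\,\cE(\psi)\qquad\mbox{for all }\psi\in\R^V.
\end{equation}
With $q=2d/(d-2)$, this is the standard way to express that the spectral dimension is at least $d>2$.

\begin{theorem}\label{thm.main}
There are an absolute constant $C_0$ and a constant $\beta_0=\beta_0(A,B,q,\sigma)$ with the following
property. For every network satisfying \eqref{local} and \eqref{Sobolev} and every $\beta\ge\beta_0$,
\begin{equation}\label{LRO}
 \la S_x\cdot S_y\ra\ge 1-\frac{C_0A}{\beta}\qquad\mbox{for all } x,y\in V.
\end{equation}
More generally, if the oscillators in a nonempty set $P\subset V$ are held at $e_1$, then
$\la S_x\cdot e_1\ra\ge 1-C_0A/\beta$ for all $x\in V$.
\end{theorem}

By \eqref{order}, the same bound holds for the long-time average of $|r(t)|^2$, for all initial data
and regardless of $|V|$. Lemma~\ref{lem.MW} shows that the order $\beta^{-1}$ cannot be improved. It
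also shows that the conclusion fails on large squares in $\Z^2$, where the resistances are unbounded.

Theorem~\ref{thm.main} has a counterpart for infinite networks.

\begin{corollary}\label{cor.infinite}
Let $V$ be countably infinite, let \eqref{local} hold, and suppose that
$e^{-tL}(u,u)\le Ct^{-d/2}$ for some $d>2$ and all $u\in V$, $t>0$. Then there is $C'$ such that, for all
large $\beta$, the interaction \eqref{Gibbs} has a Gibbs state with
$\la S_x\cdot e_1\ra\ge 1-C'/\beta$ for all $x\in V$.
\end{corollary}

\begin{remark}\label{rem.transitive}
Every transient, connected, locally finite vertex-transitive graph satisfies this heat kernel bound with
$d=3$ \cite[\S\S5, 14]{Woe00}. On recurrent graphs there is no spontaneous magnetization
\cite{MerWag94}. Thus, the XY and Heisenberg models on a vertex-transitive graph are spontaneously
magnetized at low temperature if and only if the graph is transient.
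\end{remark}

\subsection{Self-similar networks}

Let $K$ be the attractor of $k\ge2$ similitudes $f_1,\dots,f_k$ with a common ratio $\varrho\in(0,1)$.
As in \cite{Med26}, the oscillators at level $N$ are labeled by the words $w\in V_N=\{1,\dots,k\}^N$, that
is, by the cells $f_w(K)$, where $f_w=f_{w_1}\circ\dots\circ f_{w_N}$. Suppose that the weight between two
cells is determined by their relative position, measured in units of the cell size. Then the network at
level $N+1$ contains $k$ copies of the network at level $N$. This is the only feature of the construction
that we use.

\begin{definition}\label{df.ss}
A \emph{self-similar network} is a sequence of connected networks $(V_N,J^N)$, $N\ge1$, which satisfy
\eqref{local} with fixed $B$ and $\sigma$, and for which
\[
 J^{N+1}_{iw,iv}\ge J^N_{wv},\qquad 1\le i\le k,\quad w,v\in V_N.
\]
It \emph{synchronizes} if $\inf_N\min_{x,y\in V_N}\la S_x\cdot S_y\ra>0$ for some $\beta<\infty$.
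\end{definition}

Let $\lambda_N$ be the smallest positive eigenvalue of the Laplacian at level $N$. We say that the
network has spectral dimension $d_s$ if $\lambda_N=|V_N|^{-2/d_s+o(1)}$.

\begin{theorem}\label{thm.ss}
Consider a self-similar network.
\begin{enumerate}
\item If $\lambda_N\ge c|V_N|^{-\gamma}$ for some $c>0$, $\gamma<1$ and all $N$, then there is $C$ such
that, for all large $\beta$, we have $\la S_x\cdot S_y\ra\ge1-C/\beta$ for all $N$ and $x,y\in V_N$.
\item If $\liminf_{N\to\infty}|V_N|\lambda_N=0$, then the network does not synchronize.
\end{enumerate}
In particular, the network synchronizes if $d_s>2$ and does not synchronize if $d_s<2$.
\end{theorem}

\section{Background on stable polynomials and Pick functions}\label{sec.stable}

A polynomial is called \emph{stable} if it does not vanish when all its variables have positive real
parts. We use three standard facts.
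\begin{itemize}
\item[(GWS)] \emph{The Grace--Walsh--Szeg\H{o} theorem} \cite[\S3.4]{RahSch02}. If a polynomial $G$ is
symmetric and affine in each variable, and $a_1,\dots,a_m$ lie in an open half-plane, then
$G(a_1,\dots,a_m)=G(a,\dots,a)$ for some $a$ in that half-plane.
\item[(LS)] \emph{The Lieb--Sokal lemma} \cite[Proposition~2.2]{LieSok81}. If $Q$ and $G$ are stable,
then $Q(\partial)G$ is stable or identically zero.
\item[(H)] \emph{The Hurwitz theorem.} A locally uniform limit of nonvanishing holomorphic functions on a
domain is nonvanishing or identically zero. In particular, setting a variable of a stable polynomial to
$0$ gives a polynomial that is stable or identically zero.
\end{itemize}

We also need a bound on the nonlinear part of a Pick function of many variables. It is essential that
the constants do not depend on the number of variables.

\begin{lemma}\label{lem.Pick}
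There are absolute constants $c_*\in(0,1)$ and $C$ such that the following holds. Let $G$ be holomorphic
in a polydisc $\{y\in\C^T: |y_t|<r_t\}$ and real at real points. Suppose that $\im G(y)\ge0$ whenever
$\im y_t\ge0$ for all $t$. Then $a_t:=\partial_{y_t}G(0)\ge0$ and
\[
 \Big|G(y)-G(0)-\sum_ta_ty_t\Big|\le C\sum_t\frac{a_t|y_t|^2}{r_t},
 \qquad\mbox{provided } |y_t|\le c_*r_t \mbox{ for all } t.
\]
\end{lemma}

The proof is given in the Appendix.

\section{Pinned networks}\label{sec.pinned}

All constants in this section are absolute. For $n=2$, we regard the spins as vectors in $\R^3$ with
$S^{(3)}=0$. We put $S^\pm=S^{(1)}\pm iS^{(2)}$, so that
\[
 S_u\cdot S_v=\tfrac12\big(S_u^+S_v^-+S_u^-S_v^+\big)+S_u^{(3)}S_v^{(3)}.
\]

\subsection{The Lee--Yang property}

\begin{definition}
A \emph{pinned network} $\cN$ consists of a finite set $F$ of free nodes, a finite nonempty set $T$ of
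terminals, and symmetric couplings $j_{uv}\ge0$ on $F\sqcup T$. For $y\in\C^T$, the spin at a terminal $t$
is defined by $S_t^\pm=e^{\pm y_t}$, $S_t^{(3)}=0$, and
\[
 Z(y)=\int\exp\Big(\sum_{\{u,v\}}j_{uv}\,S_u\cdot S_v\Big)\prod_{u\in F}dS_u .
\]
Where $Z(y)\ne0$, we denote by $\Phi_w^\pm(y)$ the expectation of $S_w^\pm$ with respect to the
normalized integrand. The \emph{magnetization} at $w$ is $m_w=\Phi_w^+(0)$.
\end{definition}

The choice $y_t=i\theta_t$ holds the terminal $t$ at the angle $\theta_t$. Rotations in the first
coordinate plane and the reflection $S^{(2)}\mapsto-S^{(2)}$ give, after analytic continuation,
\begin{equation}\label{symm}
 Z(y+z\1)=Z(y)=Z(-y),\qquad \Phi_w^\pm(y+z\1)=e^{\pm z}\Phi^\pm_w(y),\qquad \Phi_w^-(y)=\Phi_w^+(-y)
\end{equation}
for $z\in\C$. Reflecting only the free spins shows that $Z$ and $\Phi_w^\pm$ are real for real $y$.

\begin{lemma}\label{lem.LY}
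Suppose that $|\im y_t|<\pi/2$ for all $t\in T$. Then $Z(y)\neq0$, and for every $w\in F$,
\begin{equation}\label{LY}
 1+a\,\Phi_w^+(y)+b\,\Phi_w^-(y)+ab\neq0\qquad\mbox{whenever } \re a>0,\ \re b>0.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $F\neq\emptyset$. Let
\[
 \Pi(S;a,b)=(1+S^{(3)})+aS^++bS^-+ab\,(1-S^{(3)}).
\]
For a real unit vector $S$, we have $\Pi=(\xi+a\zeta)(\bar\xi+b\bar\zeta)$, where $|\xi|^2=1+S^{(3)}$,
$|\zeta|^2=1-S^{(3)}$, and $\zeta\bar\xi=S^+$. Hence the polynomial
\begin{equation}\label{site}
 \int\prod_{l=1}^m\Pi(S;a_l,b_l)\,dS
\end{equation}
is affine in each variable, symmetric in $a_1,\dots,a_m$, and separately symmetric in $b_1,\dots,b_m$. Let
us evaluate it when all $a_l=a$ and all $b_l=b$.

For $n=2$ we obtain $\sum_l\binom ml^2x^l$ with $x=ab$. This equals $(1-x)^m$ times the $m$th Legendre
polynomial at $(1+x)/(1-x)$, so it vanishes only for negative $x$. For $n=3$, write $\Pi=1+ab+v\cdot S$
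with $v=(a+b,\,i(a-b),\,1-ab)$. The moments of $v\cdot S$ depend only on $v\cdot v=(1+ab)^2$, and the
integral equals $2^m(1+ab)^m/(m+1)$. A product of two numbers from the open right half-plane is never
negative. By (GWS), applied first to the $a_l$ and then to the $b_l$, the polynomial \eqref{site} is
stable. At a terminal, with $x_t=e^{y_t}$, the polynomial $x_t\Pi(S_t;a,b)=(1+ax_t)(x_t+b)$ is stable in
$(a,b,x_t)$.

Next, for $\eta\in[0,1]$ consider
\[
 Q_\eta(a,b,a',b')=\frac{1-\eta}4(1+ab)(1+a'b')+\frac\eta2(1+ab')(1+a'b).
\]
This polynomial is stable. Indeed, both products are stable, and their ratio is $\mu(a)/\mu(a')$ with
$\mu(x)=(1+xb')/(1+xb)$. The map $\mu$ sends the right half-plane onto a disc or a point, and the image
does not contain $0$. By convexity, the ratio is not negative. Comparing coefficients, we find
\begin{equation}\label{edge}
 Q_\eta(\partial)\big[\Pi(S;a,b)\,\Pi(S';a',b')\big]\Big|_{a=b=a'=b'=0}=1+\eta\,S\cdot S'.
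\end{equation}

Fix an integer $p>\max j_{uv}$ and join every pair $\{u,v\}$ by $p$ edges. To each end $u$ of each edge
attach a factor $\Pi(S_u;\cdot,\cdot)$ with its own pair of variables. Attach one more factor
$\Pi(S_w;a,b)$ to $w$. Multiply all factors and integrate over the free spins. The result is a product
over the nodes, and, up to a monomial in the $x_t$, it is a stable polynomial. Now apply \eqref{edge} with
$\eta=j_{uv}/p$ to every edge. By (LS) and (H), the function
\[
 \int\Pi(S_w;a,b)\prod_{\{u,v\}}\Big(1+\frac{j_{uv}}p\,S_u\cdot S_v\Big)^p\prod_{u\in F}dS_u
\]
is nonvanishing or identically zero in the domain $\re a>0$, $\re b>0$, $|\im y_t|<\pi/2$. So is its limit
as $p\to\infty$. The terms containing $S_w^{(3)}$ integrate to zero by reflection. At $a=b=0$ the limit is
therefore $Z(y)$, and $Z(0)>0$. By (H), neither the limit nor $Z$ has zeros in the domain. The limit is
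$Z(y)$ times the left-hand side of \eqref{LY}.
\end{proof}

By \eqref{symm}, $Z$ has no zeros in the convex domain
\[
 \cD=\{y\in\C^T:\ |\im y_t-\im y_{t'}|<\pi \mbox{ for all } t,t'\}.
\]
Fix $w\in F$. Setting $b=0$ in \eqref{LY} and using (H), we see that $\re\Phi^+_w\ge0$ when
$|\im y_t|<\pi/2$ for all $t$. By the open mapping theorem, either $\Phi_w^+\equiv0$, or $\re\Phi_w^+>0$
there and $m_w>0$. In the second case we define holomorphic functions on $\cD$ by
\[
 U(y)=U_w(y)=\log\Phi_w^+(y),\qquad \tilde U(y)=-U(-y),\qquad W=U-\tilde U,
\]
with $U(0)$ real. They are real at real points, and $U(y+z\1)=U(y)+z$. Shifting by $\pm i\pi/2$, we obtain
\begin{equation}\label{upper}
 \im U(y),\ \im\tilde U(y)\in(0,\pi)\qquad\mbox{if } \im y_t\in(0,\pi)\mbox{ for all } t.
\end{equation}
Consequently, $\omega_w:=\nabla U(0)=\nabla\tilde U(0)$ is a probability vector on $T$. It plays the role
of harmonic measure. We write $\omega_w(\phi)$ and $\Var_w\phi$ for the mean and the variance of
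$\phi\in\R^T$ with respect to it. If $m_w=0$, we let $\omega_w$ be any probability vector. For a terminal
$t$, we have $m_t=1$, and we let $\omega_t$ be the point mass at $t$. In all cases,
$\nabla\Phi_v^\pm(0)=\pm m_v\omega_v$.

\subsection{Stiffness and magnetization}

\begin{definition}
The \emph{response form} of $\cN$ is
\[
 \cR(\phi)=\frac{d^2}{dz^2}\log Z(z\phi)\Big|_{z=0},\qquad\phi\in\R^T.
\]
\end{definition}

\begin{lemma}\label{lem.cond}
The response form is a Dirichlet form:
\begin{equation}\label{cond}
 \cR(\phi)=\sum_{\{t,t'\}\subset T}c_{tt'}(\phi_t-\phi_{t'})^2,\qquad
 c_{tt'}=c_{t't}=\sum_{v\in F\cup T}j_{tv}\,m_v\,\omega_v(t')\ge j_{tt'}.
\end{equation}
\end{lemma}
\begin{proof}
We have $\partial_{y_t}\log Z=\frac12\sum_vj_{tv}(e^{y_t}\Phi_v^--e^{-y_t}\Phi_v^+)$. The derivative of
this expression at $y=0$ in the direction $\phi$ is $\sum_vj_{tv}m_v(\phi_t-\omega_v(\phi))$. Thus the
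Hessian of $\log Z$ at $0$ is a symmetric matrix with zero row sums and off-diagonal entries $-c_{tt'}$.
\end{proof}

The next lemma shows that an oscillator which resists small rotations is well aligned.

\begin{lemma}\label{lem.stiff}
Let $w\in F$, let $\cR'$ be the response form of the network obtained by making $w$ a terminal, and
suppose that $\kappa:=\cR'(\1_w)>0$. Then the magnetization in the original network satisfies
$m_w\ge1-C_1/\kappa$.
\end{lemma}
\begin{proof}
Let $Z'$ be the partition function of the new network. The entire function $z\mapsto Z'(z\1_w)$ is even
and $2\pi i$-periodic. Hence it equals $g(\cosh z)$, where $g$ is entire, and $g$ has exponential type
because $|\sinh z|\le1+|\cosh z|$. By invariance under the orthogonal maps that fix $e_1$, the law of $S_w$
in the original network with $y=0$ has density proportional to $g(S_w^{(1)})$.

Since $z\1_w\in\cD$ for $|\im z|<\pi$, all zeros $x_l$ of $g$ lie in $(-\infty,-1]$. By the Hadamard
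factorization theorem, $(\log g)''(x)=-\sum_l(x-x_l)^{-2}\le0$ for $x>-1$. Moreover,
$(\log g)'(1)=\kappa$. Therefore $g(x)e^{-\kappa x}$ is nondecreasing on $[-1,1]$, and Chebyshev's
correlation inequality gives
\[
 m_w\ge\frac{\int S^{(1)}e^{\kappa S^{(1)}}dS}{\int e^{\kappa S^{(1)}}dS}\ge1-\frac{C_1}\kappa .\qedhere
\]
\end{proof}

\subsection{Rigidity}

The following estimate is the core of the proof. It says that a small twist of the terminals rotates the
mean of a well-aligned spin but hardly shortens it. We write $U_w''$ for the Hessian of $U_w$ at $0$.

\begin{lemma}\label{lem.rigid}
There are $\delta_0\in(0,1/2)$ and $C$ such that, if $w\in F$ and $m_w\ge1-\delta$ with
$0<\delta\le\delta_0$, then
\[
 U_w''(\phi,\phi)\le C\delta^{1/10}\Var_w\phi\qquad\mbox{for all }\phi\in\R^T.
\]
\end{lemma}

\begin{proof}
We drop the subscript $w$. The function $W$ is even, $U+\tilde U$ is odd, and $W''=2U''$. Since
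$U(y+z\1)=U(y)+z$, adding a constant to $\phi$ does not change $U''(\phi,\phi)$. It is thus enough to show
that
\begin{equation}\label{goal}
 W''(\phi,\phi)\le C\delta^{1/10}\qquad\mbox{whenever }\omega(\phi^2)\le1.
\end{equation}

\emph{Step 1: a consequence of \eqref{LY}.} For $\re a>0$, the root $b=-(1+a\Phi^+)/(\Phi^-+a)$ of the
left-hand side of \eqref{LY} has nonpositive real part. Thus
$\re\big[(1+a\Phi^+)\overline{(\Phi^-+a)}\big]\ge0$. Letting $a\to ix$, we get
\[
 \re\Phi^--x\im\big(\Phi^+\overline{\Phi^-}\big)+x^2\re\Phi^+\ge0\qquad\mbox{for all }x\in\R.
\]
Hence $(\im\Phi^+\overline{\Phi^-})^2\le4\re\Phi^+\re\Phi^-$. Let $\im y_t\in(0,\pi)$ for all $t$, and apply
this inequality at the point $y-\frac{i\pi}2\1$. There $\Phi^+=-ie^{U(y)}$ and $\Phi^-=ie^{-\tilde U(y)}$.
With $p=\im U(y)$ and $\tilde p=\im\tilde U(y)$, we obtain
$e^{\re W(y)}\sin^2(p+\tilde p)\le4\sin p\,\sin\tilde p$, or equivalently
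\begin{equation}\label{key}
 \sin^2\frac{p-\tilde p}2\le\sin^2\frac{p+\tilde p}2\,
 \Big(1-e^{\re W(y)}\cos^2\frac{p+\tilde p}2\Big).
\end{equation}
The last factor must be nonnegative. Letting $\im y\to0$, we conclude that
\begin{equation}\label{Wneg}
 W\le0\quad\mbox{on }\R^T,\qquad\mbox{whereas}\qquad W(0)=2\log m\ge-4\delta .
\end{equation}
Further, by \eqref{upper}, Lemma~\ref{lem.Pick} applies to $U$ and $\tilde U$ in the unit polydisc. For
$\|y\|_\infty\le c_*$ it gives
\begin{equation}\label{small}
 |U(y)-U(0)|+|\tilde U(y)-\tilde U(0)|\le C\omega(|y|),\qquad |W(y)-W(0)|\le C\omega(|y|^2).
\end{equation}

\emph{Step 2: bounded twists.} Let $\psi$ be real with $\|\psi\|_\infty\le1$. The even function
$z\mapsto W(z\psi)-W(0)$ is bounded by $C$ for $|z|\le c_*$. By the Cauchy estimates and \eqref{Wneg},
\[
 0\ge W(z\psi)\ge-4\delta+\tfrac12z^2W''(\psi,\psi)-Cz^4,\qquad 0\le z\le c_*/2.
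\]
Taking $z=c_*\delta^{1/4}/2$ and rescaling, we obtain
\begin{equation}\label{bulk}
 W''(\psi,\psi)\le C\delta^{1/2}\|\psi\|_\infty^2\qquad\mbox{for all }\psi\in\R^T.
\end{equation}

\emph{Step 3: a polydisc adapted to $\phi$.} Fix $\phi$ with $\omega(\phi^2)\le1$ and put
\[
 r_t=c_*\min\big\{1,\ \delta^{1/2}(1+|\phi_t|)\big\}.
\]
Then $\omega(r)\le2\delta^{1/2}$ and $\omega(r^2)\le4\delta$. Suppose that $|y_t|<r_t$ and $\im y_t>0$ for
all $t$. By \eqref{Wneg} and \eqref{small}, we have $0<p,\tilde p\le C\delta^{1/2}$ and
$|W(y)|\le C\delta$. So the last factor in \eqref{key} is at most $C\delta$. If $\delta_0$ is small enough,
it follows that $|p-\tilde p|\le C'\delta^{1/2}(p+\tilde p)$. This means that
\[
 G=C'\delta^{1/2}(U+\tilde U)+W
\]
satisfies the hypotheses of Lemma~\ref{lem.Pick} in the polydisc with radii $r_t$. Its gradient at $0$ is
$2C'\delta^{1/2}\omega$, and its Hessian at $0$ is $W''$. Therefore, for all $\psi\in\R^T$,
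\[
 |W''(\psi,\psi)|\le \Gamma(\psi):=C\sum_t\omega(t)\,\psi_t^2\Big(\delta^{1/2}+\frac1{1+|\phi_t|}\Big).
\]
Since $W''$ is symmetric, this implies $|W''(\psi,\psi')|\le\Gamma(\psi)^{1/2}\Gamma(\psi')^{1/2}$.

\emph{Step 4: conclusion.} Let $\phi^0=\phi\,\1_{\{|\phi|\le\delta^{-1/5}\}}$. Then
$\Gamma(\phi-\phi^0)\le C\delta^{1/5}$ and $\Gamma(\phi+\phi^0)\le C$. Using \eqref{bulk}, we get
\[
 W''(\phi,\phi)=W''(\phi^0,\phi^0)+W''(\phi-\phi^0,\phi+\phi^0)\le C\delta^{1/2-2/5}+C\delta^{1/10}.
\]
This proves \eqref{goal}.
\end{proof}

\subsection{Releasing pins}

Let $X\subset F$ be nonempty, and let $\cN'$ be obtained from $\cN$ by making the nodes of $X$ terminals.
We interpolate between these two networks. For $H\ge0$, the network $\cN_H$ is obtained from $\cN$ by
attaching to each $w\in X$ a new terminal $w^*$, which is coupled only to $w$, with strength $H$. The
response forms of $\cN$, $\cN'$, and $\cN_H$ are denoted by $\cR$, $\cR'$, and $\cR_H$. We write
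$\osc\psi=\max\psi-\min\psi$.

\begin{lemma}\label{lem.release}
There is $C_2\ge1$ such that the following holds. Let $0<\delta\le\delta_0$, and suppose that
$m_w\ge1-\delta$ in $\cN_H$ for all $w\in X$ and $H\ge0$. Then every $\psi\in\R^T$ has an extension
$\psi'$ to $T\cup X$ with
\[
 \cR'(\psi')\le C_2|X|^{\epsilon}\big(\cR(\psi)+(\osc\psi)^2\big),\qquad\epsilon=C_2\delta^{1/10}.
\]
\end{lemma}

\begin{proof}
Let $E(H)$ be the minimum of $\cR_H(\phi)$ over all extensions $\phi$ of $\psi$ to the new terminals. By
Lemma~\ref{lem.cond}, we may restrict the minimum to the compact set of extensions with values in
$[\min\psi,\max\psi]$. The form $\cR_H$ depends smoothly on $H$, so $E$ is locally Lipschitz on
$[0,\infty)$. Clearly, $E(0)=\cR(\psi)$.

To find the limit as $H\to\infty$, substitute $S_w^\pm=e^{\pm y_{w^*}}\hat S_w^\pm$, $w\in X$, in the
partition function $Z_H$. For imaginary $y$ this is a rotation, and the resulting identity extends to all
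$y$ by analyticity. The new couplings become $\exp(H\hat S_w^{(1)})$ and, after normalization, concentrate
each $\hat S_w$ at $e_1$. Hence $Z_H$, divided by a constant, converges locally uniformly to the partition
function of $\cN'$, with $w^*$ in the role of $w$. Therefore $\cR_H\to\cR'$, and
$E(\infty):=\lim_{H\to\infty}E(H)$ is the minimum of $\cR'$ over the extensions of $\psi$.

We now estimate the derivative of $E$. We have
\[
 \partial_H\log Z_H(y)=\frac12\sum_{w\in X}\Big(e^{U_w(y)-y_{w^*}}+e^{U_w(-y)+y_{w^*}}\Big),
\]
and thus, for fixed $\phi$,
\begin{equation}\label{flow}
 \partial_H\cR_H(\phi)=\sum_{w\in X}m_w\Big[\big(\omega_w(\phi)-\phi_{w^*}\big)^2+U_w''(\phi,\phi)\Big].
\end{equation}
Let $H>0$ and let $\phi$ be a minimizer with values in $[\min\psi,\max\psi]$. By \eqref{cond}, the
conductances at $w^*$ are $c_{w^*t}=Hm_w\omega_w(t)$. Minimality in $\phi_{w^*}$ therefore gives
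$\phi_{w^*}=\omega_w(\phi)$, and the first term in \eqref{flow} vanishes. It also follows that
\[
 H\sum_{w\in X}m_w\Var_w\phi=\sum_{w\in X}\sum_{t\neq w^*}c_{w^*t}(\phi_t-\phi_{w^*})^2\le2E(H).
\]
In addition, $\Var_w\phi\le(\osc\psi)^2$.

If $w\in X$ is made a terminal of $\cN_H$, then $c_{ww^*}\ge H$. Hence Lemma~\ref{lem.stiff} and the
hypothesis give $1-m_w\le\min\{\delta,C_1/H\}$. Since $E(H')\le\cR_{H'}(\phi)$ for all $H'$, with equality
at $H'=H$, Lemma~\ref{lem.rigid} yields, for almost every $H$,
\[
 E'(H)\le C\min\{\delta,\,C_1/H\}^{1/10}\,\min\Big\{\frac{2E(H)}H,\ |X|(\osc\psi)^2\Big\}.
\]
We integrate this inequality over three intervals and obtain
\[
 E(1/|X|)\le\cR(\psi)+C(\osc\psi)^2,\qquad E(1)\le|X|^{C\delta^{1/10}}E(1/|X|),\qquad E(\infty)\le CE(1).
\]
The last bound uses $\int_1^\infty H^{-11/10}dH<\infty$. Together, these bounds prove the lemma.
\end{proof}

\section{Long-range order}\label{sec.proofs}

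\subsection{Preparation}

Let $(V,J)$ satisfy \eqref{local} and \eqref{Sobolev}. We call $f\in\R^V$ \emph{neutral} if
$\sum_uf_u=0$. The two assumptions are used only through the following lemma. It says that a neutral charge
can be spread out by a current of small energy, supported on a set of polynomial size.

\begin{lemma}\label{lem.spread}
There are $M,\ell\ge1$, depending only on $A,B,q,\sigma$, with the following property. Let $f$ be neutral
with $\|f\|_1=1$ and $\|f\|_\infty=\rho$, and let $0<\eta\le1$. Then there are a set $X\subset V$ with
$|X|\le M\eta^{-\ell}$ and a decomposition $f=f^1+f^2$ into neutral functions, such that $f^1$ is supported
in $X$ and
\[
 |(f^1,\psi)|\le A^{1/2}\rho^{1/q}\,\cE^X(\psi)^{1/2}\quad\mbox{for all }\psi,\qquad
 \|f^2\|_1\le6,\qquad\|f^2\|_\infty\le\eta .
\]
\end{lemma}

\begin{proof}
By \eqref{Sobolev}, the network is connected. Solve $Lg=f$, and choose the additive constant so that
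$\|g\|_q^2\le A\cE(g)$. By H\"older's inequality, $\cE(g)=(f,g)\le\rho^{1/q}\|g\|_q$. Hence
\[
 \cE(g)\le A\rho^{2/q},\qquad\|g\|_\infty\le\|g\|_q\le A.
\]
Let $\xi=\eta/(4B)$ and $g^0=(g-\xi)_+-(-g-\xi)_+$. Then $\cE(g^0)\le\cE(g)$. The support $X_0$ of $g^0$
has at most $(A/\xi)^q$ elements, and $\|g^0\|_1\le A(A/\xi)^q$. Since $|g-g^0|\le\xi$, we have
\[
 \|f-Lg^0\|_\infty\le2B\xi=\eta/2 .
\]
The function $L(g-\xi)_+$ is at most $f$ where $g>\xi$, and at most $0$ elsewhere. As it is neutral, its
$\ell^1$ norm is at most $2$. The same holds for $L(-g-\xi)_+$, so $\|f-Lg^0\|_1\le5$.

It remains to discard the weak links. Let $L'$ be the Laplacian with weights
$J_{uv}\1_{\{J_{uv}\ge\zeta\}}$, where $\zeta$ is defined by $4AB(A/\xi)^q\zeta^\sigma=\eta$. By
\eqref{local},
\[
 \|(L-L')g^0\|_1\le2B\zeta^\sigma\|g^0\|_1\le\eta/2 .
\]
Put $f^1=L'g^0$ and $f^2=f-f^1$. The bounds on $f^2$ follow. Let $X$ consist of $X_0$ and all nodes joined
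to $X_0$ by a weight at least $\zeta$. Then $|X|\le(1+B/\zeta)|X_0|\le M\eta^{-\ell}$ for suitable $M$ and
$\ell$, and $f^1$ is supported in $X$. Finally, $|(f^1,\psi)|\le\cE(g^0)^{1/2}\cE^X(\psi)^{1/2}$ by the
Cauchy--Schwarz inequality.
\end{proof}

\subsection{The proof of Theorem~\ref{thm.main}}

For a nonempty set $P\subset V$ and $h\in[0,\infty)^V$, let $\cN(P,h)$ be the following pinned network. Its
free nodes are $V\setminus P$. Its terminals are the nodes of $P$ and one additional node $o$. The couplings
are $j_{uv}=\beta J_{uv}$ and $j_{uo}=h_u$ for $u,v\in V$. Denote its response form by $\cR_{P,h}$. Put
$s=1/(2q)$ and
\[
 [\psi]_P=\sup\left\{\frac{|(f,\psi)|}{\|f\|_1^{1-s}\|f\|_\infty^{s}}:\
 f\neq0\mbox{ is neutral and supported in }P\right\},
\]
with $[\psi]_P=0$ if $|P|=1$. This seminorm is finite. Taking $f=\1_x-\1_y$ gives
\begin{equation}\label{osc}
 |\psi_x-\psi_y|\le2[\psi]_P,\qquad x,y\in P.
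\end{equation}

We fix the parameters. Define $\vartheta\in(0,1)$ by $96\,C_2^{1/2}\vartheta^s=1$, and let
\[
 \tau=\frac{256\,C_2A}\beta,\qquad\delta=4C_1\tau,\qquad\epsilon=C_2\delta^{1/10}.
\]
Choose $\beta_0=\beta_0(A,B,q,\sigma)$ so that, for $\beta\ge\beta_0$,
\begin{equation}\label{param}
 \tau\le1,\qquad\delta\le\delta_0,\qquad\ell\epsilon\le s,\qquad(M\vartheta^{-\ell})^{\epsilon/2}\le2.
\end{equation}

We claim that for every nonempty $P\subset V$ and every $h$,
\begin{align}
 m_w&\ge1-\delta\quad\mbox{in }\cN(P,h), && w\in V\setminus P,\label{claim-m}\\
 [\psi]_P^2&\le\tau\,\cR_{P,h}(\psi), && \psi\in\R^{P\cup\{o\}}.\label{claim-R}
\end{align}
The theorem follows from \eqref{claim-m} with $h=0$ and $C_0=1024\,C_1C_2$. For \eqref{LRO}, take
$P=\{y\}$ and use rotation invariance.

We argue by downward induction on $P$. Assume that \eqref{claim-R} holds for all sets strictly containing
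$P$ and for all $h$. For $P=V$ this assumption is void.

Let $w\notin P$. Since $P\neq\emptyset$, \eqref{osc} gives $[\1_w]_{P\cup\{w\}}\ge1/2$. By the induction
hypothesis, $\cR_{P\cup\{w\},h}(\1_w)\ge1/(4\tau)$. Lemma~\ref{lem.stiff} now gives \eqref{claim-m} for $P$
and all $h$.

We turn to \eqref{claim-R}. By Lemma~\ref{lem.cond}, we may assume that $\psi_o$ lies between the minimum
and the maximum of $\psi$ on $P$. Then $\osc\psi\le2[\psi]_P$. Put
\[
 \Theta^2=\cR_{P,h}(\psi)+[\psi]_P^2 .
\]
Let $f$ be neutral and supported in $P$, with $\|f\|_1=1$ and $\|f\|_\infty=\rho\le1$. Apply
Lemma~\ref{lem.spread} with $\eta=\vartheta\rho^2$, and let $P'=P\cup X$. By \eqref{param},
\begin{equation}\label{size}
 |X|^{\epsilon/2}\le(M\vartheta^{-\ell})^{\epsilon/2}\rho^{-\ell\epsilon}\le2\rho^{-s}.
\end{equation}
We show that $\psi$ has an extension $\psi'$ to $P'\cup\{o\}$ such that
\begin{equation}\label{ext}
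 \cR_{P',h}(\psi')^{1/2}\le4C_2^{1/2}\rho^{-s}\Theta,\qquad
 [\psi']_{P'}\le[\psi]_P+4(C_2\tau)^{1/2}\rho^{-s}\Theta .
\end{equation}
If $P'=P$, take $\psi'=\psi$. Otherwise, apply Lemma~\ref{lem.release} to $\cN(P,h)$ and the set
$X\setminus P$. Its hypothesis holds by \eqref{claim-m}, because the magnetizations in the interpolating
network coincide with those in $\cN(P,h+H\1_{X\setminus P})$. Together with \eqref{size}, the lemma gives
the first bound in \eqref{ext}. The second one follows from the induction hypothesis for $P'$.

Both $f^1$ and $f^2$ are supported in $P'$, and $\beta\cE^X(\psi')\le\cR_{P',h}(\psi')$ by \eqref{cond}.
Hence
\[
 |(f,\psi)|\le|(f^1,\psi')|+|(f^2,\psi')|
 \le\rho^{2s}\Big((A/\beta)^{1/2}\,\cR_{P',h}(\psi')^{1/2}+6\vartheta^s[\psi']_{P'}\Big).
\]
We insert \eqref{ext}, divide by $\rho^s$, and take the supremum over $f$. By the choice of $\tau$ and
$\vartheta$,
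\[
 [\psi]_P\le\Big(4(C_2A/\beta)^{1/2}+24\,C_2^{1/2}\vartheta^s\tau^{1/2}\Big)\Theta+6\vartheta^s[\psi]_P
 \le\frac12\tau^{1/2}\Theta+\frac1{16}[\psi]_P .
\]
Thus $[\psi]_P^2\le\frac\tau2\big(\cR_{P,h}(\psi)+[\psi]_P^2\big)$. Since $\tau\le1$, this implies
\eqref{claim-R} and completes the induction. \qed

\subsection{The proofs of Corollary~\ref{cor.infinite} and Theorem~\ref{thm.ss}}

\begin{proof}[Proof of Corollary~\ref{cor.infinite}]
By a theorem of Varopoulos \cite{Var85}, the heat kernel bound implies $\|\psi\|_q^2\le A\cE(\psi)$ for
some $A$ and all finitely supported $\psi$, where $q=2d/(d-2)$. Let $\Lambda\subset V$ be finite, and put
$h_u=\sum_{v\notin\Lambda}J_{uv}$ for $u\in\Lambda$. Take a graph $P$ with at least $|\Lambda|$ nodes from a
fixed family of cubic expanders, with unit weights. Join each $u\in\Lambda$ to its own node $u'\in P$ with
weight $h_u$. The resulting network on $\Lambda\sqcup P$ satisfies \eqref{local} with $B+6$ in place of $B$.
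Let $\tilde\cE$ be its Dirichlet form.

Suppose that $\psi$ has zero mean on $P$. Then $\|\psi\1_P\|_q^2\le\|\psi\1_P\|_2^2\le C\tilde\cE(\psi)$,
and
\[
 A^{-1}\|\psi\1_\Lambda\|_q^2\le\cE^\Lambda(\psi)+\sum_{u\in\Lambda}h_u\psi_u^2
 \le2\tilde\cE(\psi)+2B\|\psi\1_P\|_2^2 .
\]
So \eqref{Sobolev} holds with a constant independent of $\Lambda$. Holding $P$ at $e_1$ produces the Gibbs
measure in $\Lambda$ with boundary condition $e_1$. We apply Theorem~\ref{thm.main} and pass to a weak limit
along a sequence $\Lambda\uparrow V$. The limit is a Gibbs state because the interaction is summable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.ss}]
For the first part, we verify \eqref{Sobolev} uniformly in $N$. Choose $q>2$ with $1/q<(1-\gamma)/2$. For
$0\le j\le N$, partition $V_N$ into cells consisting of the $k^j$ words with given first $N-j$ letters. Let
$\psi^j$ be obtained by averaging $\psi$ over these cells. Then $\psi^0=\psi$, and $\psi^N$ is constant. Each
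cell contains a copy of the network at level $j$, so
\[
 \|\psi^{j-1}-\psi^j\|_2^2\le\|\psi-\psi^j\|_2^2\le\lambda_j^{-1}\cE(\psi)\le c^{-1}k^{\gamma j}\cE(\psi).
\]
The function $\psi^{j-1}-\psi^j$ is constant on cells of size $k^{j-1}$. Hence its $\ell^q$ norm is at most
$k^{(j-1)(1/q-1/2)}$ times its $\ell^2$ norm. Summing a geometric series, we obtain
$\|\psi-\psi^N\|_q^2\le A\cE(\psi)$ with $A$ independent of $N$. Theorem~\ref{thm.main} applies.

For the second part, let $\psi$ be a unit eigenvector for $\lambda_N$. It has zero mean, so
$\osc\psi\ge|V_N|^{-1/2}$. Therefore $R(x,y)\ge(|V_N|\lambda_N)^{-1}$ for some $x,y\in V_N$, and
Lemma~\ref{lem.MW} applies.
\end{proof}

\section{Examples}\label{sec.examples}

\begin{example}[Gaskets]
Couple two cells of the Sierpinski gasket with unit weight if they touch. Then $|V_N|=3^N$ and
$\lambda_N\asymp5^{-N}$ (cf.~\cite{Str06}). This network does not synchronize. Its Cartesian square
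approximates the product of two gaskets and has $9^N$ nodes and the same spectral gap. Since $5<9$, the
square synchronizes.
\end{example}

\begin{example}[The Menger sponge]
Here $V_N$ consists of $20^N$ unit cubes, and two cubes are coupled with unit weight if they share a face.
We show that $\lambda_N\ge c\,15^{-N}$, so that the network synchronizes.

For a cell $Q$ of side $3^j$, let $\nu_Q$ be the average of $\psi$ over the $8^j$ unit cubes of $Q$ that are
reached by choosing a corner at each of the $j$ subdivisions. Suppose that two such cells $Q$ and $Q'$ share
a face. Then the chosen cubes of each cell are distributed evenly over the same $4^j$ disjoint straight rows.
Each row has length $2\cdot3^j$ and lies in the sponge. By the Cauchy--Schwarz inequality,
\[
 (\nu_Q-\nu_{Q'})^2\le2\,(3/4)^j\,\cE^{Q\cup Q'}(\psi).
\]
The twenty subcells of a cell are connected through faces, and the value of $\nu$ on the cell is the mean of
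its values on the eight corner subcells. Let $\psi^j$ be equal to $\nu_Q$ on each cell $Q$ of side $3^j$. It
follows that $\|\psi^j-\psi^{j+1}\|_2^2\le C\,20^j(3/4)^j\cE(\psi)$. Summing the norms over $j$ gives
$\|\psi-\psi^N\|_2^2\le C\,15^N\cE(\psi)$, as claimed.
\end{example}

\begin{example}[Singular kernels]\label{ex.kernel}
Suppose that $K$ satisfies the open set condition, and let $d_H=\log k/\log(1/\varrho)$ be its Hausdorff
dimension. Fix $x_0\in K$, put $x_w=\varrho^{-N}f_w(x_0)$ for $w\in V_N$, and let
\[
 J^N_{wv}=(1+|x_w-x_v|)^{-d_H-\alpha},\qquad w\neq v,\quad\alpha>0.
\]
These weights discretize a kernel on $K\times K$ that is not integrable. A ball of radius $r\ge1$ contains
$x_v$ for at most $Cr^{d_H}$ words $v$, so \eqref{local} holds for small $\sigma$. All weights are at least
$c\varrho^{N(d_H+\alpha)}$, which gives $\lambda_N\ge c|V_N|^{-\alpha/d_H}$. Thus, the network synchronizes
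if $\alpha<d_H$.

If $d_H<2$, this condition is also necessary. Let $\alpha\ge d_H$, fix $w$, and put $r_v=1+|x_v-x_w|$ and
$\phi_v=\log r_v$. Counting each pair from the node with the smaller value of $r$, we get
\[
 \cE(\phi)\le C\sum_u\sum_{j\ge0}2^{-jd_H}\log^2(1+2^j/r_u)\le C\sum_ur_u^{-d_H}\le CN .
\]
For all but a vanishing fraction of the nodes $v$, we have $\phi_v\ge cN$, and hence $R(w,v)\ge c'N$. By
Lemma~\ref{lem.MW}, the time average \eqref{order} tends to $0$ as $N\to\infty$, for every $\beta$. This
includes the critical exponent $\alpha=d_H$. For the unit interval and $n=2$, we recover the threshold of
\cite{KunPfi76}.
\end{example}

\section{Discussion}\label{sec.discuss}

Outside the mean-field regime, the effect of self-similar organization on the synchronization of noisy
identical oscillators is captured by a single exponent. By Theorem~\ref{thm.ss}, it suffices to compare the
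spectral gap of the network with the reciprocal of its size. Self-similarity serves only to convert this
comparison into a Sobolev inequality. The hypotheses of Theorem~\ref{thm.main} are preserved when the weights
are multiplied by arbitrary factors bounded above and below, so the conclusion also applies to networks that
are only approximately self-similar.

Several questions remain open. First, at $d_s=2$ the answer depends on finer properties of the network.
Lemma~\ref{lem.MW} shows that bounded effective resistance is necessary for synchronization. This is
\eqref{Sobolev} with $q=\infty$, whereas our proof needs some $q<\infty$. Is bounded resistance sufficient?
Second, the restriction to $n\le3$ enters through Lemma~\ref{lem.LY}, and we do not treat spheres of higher
dimension. Finally, we have assumed that the intrinsic frequencies are equal. With random frequencies the
dynamics is not reversible and the stationary state is not given by \eqref{Gibbs}. The transition in that
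setting will require other methods.

\appendix
\section{Pick functions of many variables}

\begin{proof}[Proof of Lemma~\ref{lem.Pick}]
By rescaling the variables, we may assume that all $r_t=1$. The inequality $a_t\ge0$ follows from
$\im G(i\eta\1_t)\ge0$ for small $\eta>0$. Write $a(v)=\sum_ta_tv_t$.

The Koebe function $\zeta/(1-\zeta)^2$ maps the unit disc conformally onto $\C\setminus(-\infty,-1/4]$. Its
inverse $\chi(x)=x-2x^2+\cdots$ preserves the sign of the imaginary part. Let
$\hat G(x)=G\big((\chi(x_t))_{t\in T}\big)$. Denote by $G_m$ and $\hat G_m$ the homogeneous parts of degree
$m$ in the Taylor series of $G$ and $\hat G$ at $0$.

Let $v\neq0$ have nonnegative entries. The function $z\mapsto\hat G(zv)$ is holomorphic off the half-line
$(-\infty,-1/(4\|v\|_\infty)]$, is real on the rest of the real axis, and has nonnegative imaginary part in
the upper half-plane. By the Nevanlinna representation \cite[Chapter~II]{Don74},
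\[
 \hat G(zv)=G(0)+\int_{[0,\,4\|v\|_\infty]}\frac z{1+\lambda z}\,d\mu(\lambda)
\]
for a finite positive measure $\mu$. Thus $\hat G_m(v)=\int(-\lambda)^{m-1}d\mu$, and so
\[
 \hat G_2(v)\le0,\qquad|\hat G_m(v)|\le(4\|v\|_\infty)^{m-2}|\hat G_2(v)|,\quad m\ge2.
\]
Since $\hat G_2(v)=G_2(v)-2a(v^2)$, we get $G_2(v)\le2a(v^2)$. By Schwarz reflection, the function
$-G(-y)$ satisfies the same hypotheses as $G$. Hence $-G_2(v)\le2a(v^2)$ as well, and
$|\hat G_2(v)|\le4a(v^2)$. We conclude that
\begin{equation}\label{positive}
 |\hat G_m(v)|\le4^{m-1}\|v\|_\infty^{m-2}a(v^2),\qquad v\ge0,\quad m\ge2.
\end{equation}

Now let $x\in\C^T$ and $v=|x|$. Write $x$ as a combination, with coefficients $\pm1$ and $\pm i$, of four
vectors lying between $0$ and $v$. Then $\hat G_m(x)$ is a combination, with unimodular coefficients, of $4^m$
values of the associated symmetric $m$-linear form on such vectors. By the polarization identity, each of
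these values is $1/m!$ times a signed sum of $2^m$ values of $\hat G_m$ at vectors between $0$ and $mv$. Using
\eqref{positive} and $m^m\le e^mm!$, we obtain
\[
 |\hat G_m(x)|\le(32e)^m\|x\|_\infty^{m-2}a(|x|^2).
\]
Summation over $m\ge2$ gives $|\hat G(x)-G(0)-a(x)|\le Ca(|x|^2)$ for $\|x\|_\infty\le1/200$. Finally, let
$c_*=1/400$. For $\|y\|_\infty\le c_*$, take $x_t=y_t/(1-y_t)^2$. Then $\hat G(x)=G(y)$, $|x_t|\le2|y_t|$, and
$|x_t-y_t|\le3|y_t|^2$. The lemma follows.
\end{proof}

\end{document}
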